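# Resonant hypersurfaces in the normalization problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the simultaneous Poincaré-Dulac normalization of commuting germs of biholomorphisms and of holomorphic vector fields of $\mathbb C^n$, with arbitrary resonances and torsion. We prove that a holomorphic normalization exists whenever the resonances of the formal normal form occur in codimension at least two and a Brjuno-type condition, which is often automatic, holds. The criterion contains convergence theorems of Brjuno, Stolovitch and Zung. It requires no holomorphic first integral, and it shows that one additional commuting germ can force the convergence of the whole torus action. For algebraic normal forms tangent to the orbits of the torus we obtain a necessary and sufficient condition: formal conjugacy stably implies holomorphic conjugacy exactly when resonant hypersurfaces do not accumulate at the fixed point. In the simplest examples this is decided by the rational points of an algebraic curve.

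*Mathematics Subject Classification.* Primary 37F50; Secondary 32H50, 37G05.

*Key words and phrases.* Normalization problem, commuting germs, torus actions, resonances, small divisors.

## 1. Introduction

Let $f$ be a germ of biholomorphism of $\mathbb C^n$ with a fixed point at the origin $O$, and let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\mathrm df_O$. A monomial $z^Q$ in the $h$-th coordinate is *resonant* if $\lambda^Q=\lambda_h$. By the theorem of Poincaré and Dulac, a formal change of coordinates removes all the other monomials. The *holomorphic normalization problem* asks when a convergent change of coordinates does the same. Following the work of Zung [Zu] on vector fields, Raissy translated the problem into the language of torus actions.

**Theorem 1.1.** (Raissy [Ra1]) *The germ $f$ commutes with a holomorphic effective torus action with weight matrix $\Theta$ exactly when, in suitable holomorphic coordinates, all its monomials are $\Theta$-resonant.*

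She also determined which weight matrices give a Poincaré-Dulac normalization, taking torsion into account. What remains is to produce the action. For vector fields, the main results outside the Poincaré domain are the following.

**Theorem 1.2.** *Commuting germs $X_1,\dots,X_p$ of holomorphic vector fields singular at $O$ are holomorphically normalizable in each of these cases.*

(i) (Brjuno [Brj]) *We have $p=1$, the linear part is diagonal and satisfies the Brjuno condition, and a normal form is a formal multiple of it.*

(ii) (Stolovitch [St1]) *The linear part of $X_1$ belongs to a $p$-dimensional space $\mathfrak s$ of diagonal vector fields, which has the same resonances and satisfies a Brjuno condition. Moreover, the normal forms are combinations of elements of $\mathfrak s$ with formal coefficients, and their lowest order terms are generically independent.*

(iii) (Zung [Zu]) *The fields are generically independent and have $n-p$ independent common holomorphic first integrals.*

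See [I], [BW], [St2] and [MP] for related results. For biholomorphisms there are theorems on simultaneous linearization [M], [Ra2], on certain integrable families [GS], [JS], and on sectorial normalization [CS].

Our starting point is a simple observation. Suppose that a normal form multiplies the coordinates by functions $\lambda_h(u)$ of some invariants $u$. The divisors in the conjugacy equation are then the functions $\lambda(u)^Q-\lambda_h(u)$. They vanish on hypersurfaces, which may accumulate at $O$ and produce poles. In Theorem 1.2 this does not happen because the divisors can be combined into a unit. This is more than is needed. For a commuting family a pole must be a zero of the divisors of *all* the members, and there are no poles in codimension two. To turn this into a theorem we need some definitions.

**Definition 1.1.** A *commuting family* $\mathcal F=(f_1,\dots,f_s;X_{s+1},\dots,X_p)$, with $0\le s\le p$, consists of pairwise commuting germs of biholomorphisms fixing $O$ and of holomorphic vector fields singular at $O$. We use coordinates in which the semisimple parts $\Lambda_j$ of $\mathrm d(f_j)_O$, and the semisimple parts $S_j$ of the linear terms of the $X_j$, are diagonal. Let $G$ be the smallest algebraic subgroup of $(\mathbb C^*)^n$ containing the $\Lambda_j$ and the flows of the $S_j$.

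The family is in *normal form* if it commutes with $G$, that is, if it contains only monomials that are resonant for all its members. A *normalization* is a change of coordinates, tangent to the identity, that puts it in normal form.

Let $G^0$ be the identity component of $G$, let $r$ be its dimension, and put $\tau=[G:G^0]$. Let $\Theta\in M_{n\times r}(\mathbb Z)$ be the weight matrix of an isomorphism $(\mathbb C/\mathbb Z)^r\to G^0$, and set
$$Z_k=2\pi i\sum_h\Theta_{hk}z_h\partial_h,\qquad a\cdot Z=\sum_k a_kZ_k .$$
Choose $\varphi_j\in\mathbb C^r$ with $\Lambda_j^\tau=\exp(\varphi_j\cdot Z)$ for $j\le s$, and $S_j=\varphi_j\cdot Z$ for $j>s$. A formal normal form $(\hat f_j;\hat X_j)$ always exists. Its *generators* are the commuting formal vector fields
$$Y_j=\varphi_j\cdot Z+\tau\log(\Lambda_j^{-1}\hat f_j)\quad(j\le s),\qquad Y_j=\hat X_j\quad(j>s),$$
so that $\hat f_j^{\,\tau}=\exp Y_j$. We write $\hat{\mathcal O}=\mathbb C[[z_1,\dots,z_n]]$, and $\mathcal K$ for its field of fractions.

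**Definition 1.2.** A *relation* is a pair $(c,\beta)\in\mathcal K^p\times\mathcal K^r$ such that $\sum c_jY_j=\beta\cdot Z$. Put $\pi(c,\beta)=(c_1,\dots,c_s,\beta)$. The *toric module* $\mathcal M$ is the set of the vectors $\pi(c,\beta)$, with $(c,\beta)$ a relation, that belong to $\hat{\mathcal O}^{s+r}$. Let $W\subset\mathbb C^{s+r}$ be the span of all Taylor coefficients of elements of $\mathcal M$. The *resonance ideal* of $\eta\in W^*$ is
$$J(\eta)=\{\langle\eta,b\rangle\mid b\in\mathcal M\}\subset\hat{\mathcal O}.$$

**Definition 1.3.** For $N\ge2$ let $\Gamma_N$ be the set of non-zero vectors $\gamma=(m,\xi)$ with $m\in\mathbb Z^s$ and $\xi=\Theta^T(Q-e_h)$ for some $h$ and some $Q\in\mathbb N^n$ with $2\le|Q|\le N$. Put $\Gamma=\bigcup\Gamma_N$. Let $\omega(\gamma)$ be the norm of the linear form $\gamma|_W$, and let $\omega_N=\min(1,\inf_{\Gamma_N}\omega)$. We consider two conditions.

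$(\omega)$ $\ \sum_{k\ge1}2^{-k}\log(1/\omega_{2^k})<\infty$.

(A) For every $\eta$ in the closure $\Sigma$ of $\{\gamma|_W/\omega(\gamma)\mid\gamma\in\Gamma\}$, the elements of $J(\eta)$ have no common non-invertible factor.

Condition (A) says that the formal zero set of $J(\eta)$ is empty or has codimension at least two. Our main result is the following.

**Theorem 1.3.** *A commuting family satisfying $(\omega)$ and* (A) *admits a holomorphic normalization. In particular, it commutes with a holomorphic effective action of $\mathbb T^r$ with weight matrix $\Theta$. Moreover, each $f_j^\tau$ is the time-one map of a holomorphic vector field.*

The three parts of Theorem 1.2 are instances in which every $J(\eta)$ is the unit ideal (see section 8). To describe new cases, call a normal form *toric* if $Y_j=a_j\cdot Z$ with $a_j\in\hat{\mathcal O}^r$ for all $j$.

**Corollary 1.4.** *Suppose that a commuting family has a toric formal normal form. Suppose also that, for each $\xi\in\mathbb R^r\setminus\{0\}$, the series $\langle\xi,a_j-a_j(O)\rangle$, $1\le j\le p$, have no common non-invertible factor. Then the family admits a holomorphic normalization.*

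There is no arithmetic hypothesis here, and $p=2$ is allowed however large $n$ and $r$ are. Sometimes the toric shape also comes for free, and everything can be read from the first resonant terms. We state this for multi-resonant germs in the sense of [BRZ].

**Corollary 1.5.** *Let $f_1,f_2$ be commuting germs of biholomorphisms with $G=\{t\mid t^{P_1}=\dots=t^{P_d}=1\}$, where the $P_l\in\mathbb N^n$ have disjoint supports and $|P_l|\ge2$. Put $u_l=z^{P_l}$, and write the $h$-th coordinate of $\hat f_j$ as*
$$\lambda_{j,h}z_h\bigl(1+(A_ju)_h+O(u^2)\bigr),\qquad A_j\in M_{n\times d}(\mathbb C).$$
*Assume that the matrix $(A_1\ A_2)$ has rank $2d$, and that $Q^TA_1$ and $Q^TA_2$ are linearly independent for every $Q\in\mathbb R^n$ outside the span of the $P_l$. Then the pair admits a holomorphic normalization and has $d$ independent holomorphic first integrals.*

For algebraic normal forms we can identify the obstruction exactly.

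**Definition 1.4.** An *algebraic toric family* is a commuting family $\mathcal N$ in toric normal form, with $\tau=1$, such that the components of the $a_j$ lie in $\overline{\mathbb Q}[[z]]$ and are algebraic over $\mathbb Q(z)$. The *resonant set* of $\gamma=(m,\xi)\in\Gamma$ is
$$\mathcal R_\gamma=\{z\mid m_j+\langle\xi,a_j(z)\rangle=0\ \text{ for }j=1,\dots,p\}.$$
Here and below $m_j=0$ for $j>s$. We denote by $\mathcal N_k$ the trivial extension of $\mathcal N$ to $\mathbb C^n\times\mathbb C^k$.

**Theorem 1.6.** *For an algebraic toric family $\mathcal N$ the following are equivalent:*

(i) *there is a neighbourhood of $O$ in which all the resonant sets have codimension at least two;*

(ii) *for every $k\ge0$, each commuting family formally conjugated to $\mathcal N_k$ is holomorphically conjugated to it;*

(iii) *each commuting family formally conjugated to $\mathcal N_1$ admits a holomorphic normalization.*

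Example 8.3 shows that (A) cannot be omitted from Theorem 1.3, and also that it is not necessary. We do not know whether algebraicity can be replaced by $(\omega)$ in Theorem 1.6.

Some of the ideas we use are classical. The fact that an additional integral kills the resonant terms of a perturbation goes back to Poincaré [Po, Chapter V]; see also [ZS]. The use of commutation to remove cohomological obstructions is central in [M] and [DK]. Our iteration follows the scheme of [Brj], [I] and [St1], and Lemma 4.2 extends a nilpotency argument used in [Brj] and [St1]. The main additional difficulty is to divide, with only polynomial losses, by infinitely many ideals whose zero sets really cross the domain and change at each step of the iteration.

The paper is organized as follows. Section 2 fixes the notation and recalls two division theorems. In section 3 we replace biholomorphisms by periodic vector fields. In section 4 we reduce the cohomological equation to a division problem, which is solved in section 5. Section 6 proves Theorem 1.3 and the convergence part of Theorem 1.6, and section 7 proves the divergence part. The last section contains the proofs of the corollaries and some examples.

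## 2. Preliminaries

We use the maximum norm on $\mathbb C^n$, and $\mathbb D_\rho$ is the open polydisc of radius $\rho$. For a power series $F=\sum F_Qz^Q$ we denote by $\operatorname{ord}F$ its order and by $F^{[q]}$ its part of degree at most $q$. We write $F\equiv_NF'$ if $\operatorname{ord}(F-F')>N$. We put $\|F\|_\rho=\sum|F_Q|\rho^{|Q|}$, and for tuples of series we add the norms. The derivative of $F$ along a vector field $X$ is $X(F)$, so that $[X,X']=X(X')-X'(X)$.

**Remark 2.1.** The members of $\mathcal F$ act on the spaces of jets of functions. Their semisimple parts commute with each other and with $\mathcal F$. Projecting the coordinates onto the joint eigenspaces gives a formal normalization $\hat\Phi$, with $\hat f_j=\hat\Phi^{-1}f_j\hat\Phi$, which we fix from now on.

In any normal form the semisimple parts are the $\Lambda_j$ and the $S_j$. Hence a formal map conjugating two normal forms with the same linear parts commutes with $G$. Such a map transforms $\mathcal M$ by composition, so $W$, $(\omega)$ and (A) do not depend on the normal form.

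**Lemma 2.2.** *If $(m,\xi)\in\Gamma$, then $m_j+\langle\xi,\varphi_j\rangle\ne0$ for some $j$.*

*Proof.* Otherwise the character $\exp(a\cdot Z)\mapsto e^{2\pi i\langle\xi,a\rangle}$ of $G^0$ is trivial on the group generated by the $\Lambda_j^\tau$ and the flows of the $S_j$. The Zariski closure of this group has finite index in $G$, so it is $G^0$. Thus $\xi=0$, and then $m=0$. $\square$

We need Skoda's theorem only in one variable.

**Theorem 2.3.** (Skoda [Sk]) *Let $g=(g_1,\dots,g_L)$ and $\phi$ be holomorphic on a disc, with $\int|\phi|^2|g|^{-6}<\infty$, where $|g|$ is the Euclidean norm. Then $\phi=\sum\theta_lg_l$ with $\theta$ holomorphic and $\int|\theta|^2|g|^{-4}\le2\int|\phi|^2|g|^{-6}$.*

**Theorem 2.4.** (Grauert-Hironaka; see [G2], [HM]) *Let $\mathcal L$ be a matrix of convergent power series. After multiplying the coordinates by suitable positive rational numbers, there is $C$ with the following property. If $\rho\le1/C$ and $\|R\|_\rho<\infty$, there is $\psi$ such that*
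$$\|\psi\|_\rho\le\rho^{-C}\|R\|_\rho,\qquad\operatorname{ord}\psi\ge\operatorname{ord}R-C,$$
*and $\operatorname{ord}(R-\mathcal L\psi)\ge\operatorname{ord}(R-\mathcal L\psi')$ for every formal $\psi'$.*

This is division by a standard basis of the image of $\mathcal L$, for a monomial order refining the degree. The rescaling, together with constant weights on the components, makes the initial terms of the basis dominant for all small $\rho$. The last inequality holds because no monomial of the remainder is initial for an element of the image.

## 3. From biholomorphisms to periodic vector fields

Let $x\in\mathbb C^s$. A *periodic* vector field or transformation is a $\mathbb C^n$-valued power series in $z$, without constant term, whose coefficients are $\mathbb Z^s$-periodic holomorphic functions of $x$ near $\mathbb R^s$. Transformations act by $(x,z)\mapsto(x,\Psi_x(z))$, and are always tangent to the identity in $z$. Orders refer to the variable $z$. We put $D_j=\partial/\partial x_j$ for $j\le s$, and $D_j=0$ for $j>s$.

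The *weight* of the term $e^{2\pi i\langle m,x\rangle}z^Q$ in the $h$-th coordinate is $(m,\Theta^T(Q-e_h))$, and $F^\gamma$ denotes the part of $F$ of weight $\gamma$. Thus $F$ has weight zero if it is independent of $x$ and commutes with $G^0$. We set
$$\|F\|_{\sigma,\rho}=\sum|F_{m,Q}|\,e^{\sigma|m|}\rho^{|Q|},\qquad|m|=\sum|m_j|.$$

**Proposition 3.1.** *There are convergent periodic vector fields $V_j$ and a formal periodic transformation $\Psi$, with coefficients holomorphic on a common strip, such that*
$$\Psi^*(D_j+V_j)=D_j+Y_j\qquad(1\le j\le p).\tag{1}$$
*Moreover, suppose that $\Psi\circ\chi$ converges for some formal transformation $\chi$ of weight zero. Then $\hat\Phi\circ\chi$ and the $\chi^*Y_j$ converge, and $\mathcal F$ admits a holomorphic normalization.*

*Proof.* Gluing by the commuting germs $(x,z)\mapsto(x-e_j,f_j^\tau(z))$ gives a germ of complex manifold along the torus $\mathbb T^s\times\{O\}$. This torus is compact and totally real, so it has a Stein neighbourhood [G1].

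Let $\mathcal I$ be the ideal sheaf of $\{z=0\}$, and let $B_j$ be the linear part of $Y_j$. The components of $\exp(\sum_{j\le s}x_jB_j)z$ are well-defined sections of $\mathcal I/\mathcal I^2$. By Cartan's Theorem B they lift to sections of $\mathcal I$. We obtain germs $H_x$, holomorphic in $x$ on a strip, with
$$H_{x+e_j}=H_x\circ f_j^\tau,\qquad\mathrm d(H_x)_O=\exp\Bigl(\sum x_jB_j\Bigr).$$
Let $D_j+V_j$ be the image under $H$ of $\partial/\partial x_j$ for $j\le s$, and of $X_j$ for $j>s$. These fields are periodic. So is
$$\Psi_x=H_x\circ\hat\Phi\circ\exp\Bigl(-\sum x_jY_j\Bigr),$$
and it satisfies (1).

Suppose that $\Psi\circ\chi$ converges. Setting $x=0$ shows that $\hat\Phi\circ\chi$ converges, and (1) shows that the $\chi^*Y_j$ converge. Therefore
$$\chi^{-1}\Lambda_j\chi=(\chi^{-1}\hat f_j\chi)\circ\exp\bigl(-(\chi^*Y_j-\varphi_j\cdot Z)/\tau\bigr)$$
converges. The group $G$ is generated by the $\Lambda_j$ and by $G^0$, which commutes with $\chi$. So $\chi^{-1}g\chi$ converges for all $g\in G$. The convergent germ
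$$\frac1\tau\sum_{g\in G/G^0}g^{-1}\circ\chi^{-1}g\chi$$
is tangent to the identity and conjugates each $\chi^{-1}g\chi$ to $g$. It therefore normalizes the convergent family $(\hat\Phi\circ\chi)^*\mathcal F$. $\square$

## 4. The cohomological equation

In this section $V_j$ and $\Psi$ are any formal periodic objects satisfying (1).

**Lemma 4.1.** *Suppose that $V_j=P_j+R_j$, where $P_j$ has weight zero and $\operatorname{ord}R_j>N\ge1$. Put $\chi=(\Psi^0)^{-1}$, $\Psi\circ\chi=\mathrm{Id}+\psi$ and $Y_j'=\chi^*Y_j$. Then $\psi^0=0$, $\operatorname{ord}\psi>N$, and*
$$Y_j'\equiv_{2N}P_j+R_j^0,\qquad[D_j+Y_j',\psi^\gamma]\equiv_{2N}[D_j+P_j,\psi^\gamma]\equiv_{2N}R_j^\gamma\quad(\gamma\ne0).\tag{2}$$
*In particular, if all the $V_j$ have weight zero, then so does $\Psi$.*

*Proof.* Composition on the right with $\chi$ preserves weights, so $\psi^0=0$. The conjugacy equation is
$$Y_j'+(D_j+Y_j')(\psi)=(P_j+R_j)\circ(\mathrm{Id}+\psi).\tag{3}$$
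Let $\psi_k$ be the lowest homogeneous part of $\psi$, and suppose that $k\le N$. The terms of degree $k$ and weight $\gamma\ne0$ in (3) give $[D_j+B_j,\psi_k^\gamma]=0$. On such terms, the bracket with $D_j+B_j$ is the sum of the scalar $2\pi i(m_j+\langle\xi,\varphi_j\rangle)$ and a nilpotent operator. By Lemma 2.2 it is invertible for some $j$. Hence $\psi_k=0$, a contradiction.

So $\operatorname{ord}\psi>N$, and the right-hand side of (3) is $\equiv_{2N}P_j+\psi(P_j)+R_j$. Hence $Y_j'\equiv_NP_j$, and (2) follows by separating the weights. $\square$

The next lemma eliminates all derivatives of the unknown. It applies equally to the $Y_j'$.

**Lemma 4.2.** *Let $(c,\beta)$ be a relation, and let $\psi$ be a periodic vector field of weight $\gamma$. Put $\phi=2\pi i\langle\gamma,\pi(c,\beta)\rangle$ and $B=\sum\beta_k\,\mathrm dZ_k-\sum c_j\,\mathrm dY_j$, where $\mathrm d$ denotes the Jacobian matrix. Then*
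$$\phi^2\psi=(\phi-B)\sum_jc_j[D_j+Y_j,\psi].\tag{4}$$

*Proof.* We have $\sum c_jY_j(\psi)=\sum\beta_kZ_k(\psi)$ and $[Z_k,\psi]=2\pi i\xi_k\psi$. Hence
$$\sum c_j[D_j+Y_j,\psi]=(\phi+B)\psi .$$
Applying this to the fields $Y_j$ and $Z_k$, which have weight zero and commute, shows that $B$ annihilates them. On the other hand, differentiating the relation along any vector field $U$ gives
$$BU=\sum U(c_j)Y_j-\sum U(\beta_k)Z_k .$$
Thus $B^2=0$, and (4) follows. $\square$

For Theorem 1.6 we must also remove the terms of weight zero. In the toric case, let $\mathcal L$ be the $\hat{\mathcal O}$-linear map $\psi\mapsto(\psi(a_j)\cdot Z)_{1\le j\le p}$. It preserves weights, and $[D_j+Y_j,\psi]=-(\mathcal L\psi)_j$ when $\psi$ has weight zero.

**Lemma 4.3.** *Suppose that $Y_j=a_j\cdot Z$. There is $C$ such that, if $P_j=Y_j$ and $N\ge C$ in Lemma 4.1, then $R^0\equiv_{2N-C}\mathcal L\psi'$ for some formal $\psi'$.*

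*Proof.* Write $a=(a_1,\dots,a_p)$. By (2) we have $(a\circ\chi-a)\cdot Z\equiv_{2N}R^0$, so $\operatorname{ord}(a\circ\chi-a)\ge N$. The derivation $U=\log\chi$ is a power series without constant term in the operator $F\mapsto F\circ\chi-F$. Hence $\operatorname{ord}U(a)\ge N$.

By the Artin-Rees lemma, $U(a)=U_1(a)$ for a vector field $U_1$ of order at least $N-C_1$, where $C_1$ depends only on $a$. The map $\exp(U_1-U)$ preserves $a$, and $\exp(U_1-U)\circ\chi=\mathrm{Id}+\psi'$ with $\operatorname{ord}\psi'\ge N-C_1$. So $a\circ\chi=a\circ(\mathrm{Id}+\psi')$, which differs from $a+\psi'(a)$ by terms of order at least $2N-2C_1$. $\square$

## 5. Division along complex lines

We shall divide on those complex lines through $O$ that avoid the resonant set, and recover the other lines by the maximum principle. The following definition records what is needed.

**Definition 5.1.** Let $N\ge2$ and $\kappa\ge0$ be integers. A holomorphic map $F\colon\mathbb D_\rho\to\mathbb C^L$ is *$(N,\delta,\kappa)$-regular* if, for every $v$ with $|v_1|=\dots=|v_n|=1$, there is $w$ with $|w|\le1/N$ such that
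$$|F(t(v+\zeta w))|\ge\delta|t|^\kappa\qquad\text{for all }|\zeta|=1,\ |t|<\rho e^{-1/N}.$$

**Lemma 5.1.** *Let $F$ be $(N,\delta,\kappa)$-regular and bounded by $M$, with $N\ge12\kappa$. Let $\psi$ be a formal series with $F_l^2\psi\equiv_{2N}E_l$ for all $l$, where the $E_l$ are holomorphic and bounded by $\epsilon$ on $\mathbb D_\rho$. Then*
$$\|\psi^{[3N/2]}\|_{\rho e^{-2/N}}\le C\,N^{n+1}M^4\delta^{-6}\rho^{-6\kappa}\,\epsilon,$$
*where $C$ depends only on $n$, $L$ and $\kappa$.*

*Proof.* Fix $v$, $w$, $\zeta$ as in the definition, and put $v'=v+\zeta w$ and $\rho_2=\rho e^{-2/N}$. Apply Theorem 2.3 on the disc $|t|<\rho e^{-1/N}$ to $g_l(t)=F_l(tv')^2$. We get
$$t^{6\kappa}=\sum\theta_lg_l,\qquad\int|\theta|^2\le CM^8\delta^{-12}\rho^2 .$$
By the mean value inequality, $|\theta|\le CNM^4\delta^{-6}$ for $|t|\le\rho_2$.

Now $t^{6\kappa}\psi(tv')\equiv_{2N}\sum\theta_l(t)E_l(tv')$. So the homogeneous part $\psi_k$ of degree $k\le3N/2$ satisfies
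$$|\psi_k(v')|\,\rho_2^{k+6\kappa}\le CNM^4\delta^{-6}\epsilon$$
by Cauchy's inequality. By the maximum principle in $\zeta$, the same bound holds for $\psi_k(v)$. Since $v$ is arbitrary, it holds for every coefficient of $\psi_k$. There are $O(N^n)$ coefficients of degree at most $3N/2$. $\square$

We now prove regularity under condition (A). We begin with polynomial maps.

**Lemma 5.2.** *Let $T_0\colon\mathbb C^n\to\mathbb C^2$ be a polynomial map of degree at most $d$, and let $\varpi\colon\mathbb C^n\to\mathbb C^{n-2}$ be linear. Suppose that $(T_0,\varpi)$ has an isolated zero of multiplicity $\mu$ at $O$. Then there is $C$ such that, for every $T$ of degree at most $d$ close enough to $T_0$ and every $0<\varepsilon<1$, the set*
$$\{y\mid|y|\le1/C,\ |T(y)|\le\varepsilon^\mu\}$$
*is covered by $C\varepsilon^{4-2n}$ balls of radius $\varepsilon$.*

*Proof.* There are balls $U$, $U'$ centred at $O$ such that, for $T$ close to $T_0$, the map $\Xi=(T,\varpi)$ is a $\mu$-sheeted branched covering $U\cap\Xi^{-1}(U')\to U'$. Let $y$ be in the given set. We may assume that $\Xi(y)$ and $(0,\varpi y)$ lie in $\frac12U'$. Let $y_1,\dots,y_\mu$ be the preimages of $(0,\varpi y)$.

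Choose a linear form $\ell$ of norm one with $|\ell(y-y_k)|\ge c|y-y_k|$ for all $k$, where $c=c(n,\mu)>0$. The function
$$\zeta\mapsto\prod_{\Xi(y')=\zeta}\ell(y-y')$$
is holomorphic and uniformly bounded on $U'$, and it vanishes at $\Xi(y)$. Hence $\prod|y-y_k|\le C\varepsilon^\mu$. So $y$ is within $C\varepsilon$ of the union $\mathcal Z$ of the $(n-2)$-dimensional components of $\{T=0\}$.

By Bézout's theorem $\mathcal Z$ has degree at most $d^2$, so its volume in a fixed ball is uniformly bounded. By Lelong's inequality, its volume in a ball of radius $\varepsilon$ centred on $\mathcal Z$ is at least $c\varepsilon^{2n-4}$. The covering bound follows. $\square$

The relations form the kernel of the matrix with columns $Y_1,\dots,Y_p,-Z_1,\dots,-Z_r$. Cramer's rule gives a basis $K_1(Y),\dots,K_L(Y)$ of this kernel, whose entries are fixed polynomials in $z$ and in the components of the $Y_j$. If $Y'=\chi^*Y$ with $\chi$ of weight zero, the corresponding matrix has the same rank. So the $K_l(Y')$ are relations for $Y'$, and the coefficients of $\pi K_l(Y')$ lie in $W$.

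Since $\mathcal M$ is finitely generated, there is $\Delta\in\hat{\mathcal O}\setminus\{0\}$ with
$$\Delta\mathcal M\subset\sum_l\hat{\mathcal O}\,\pi K_l(Y).$$
Let $\kappa_0=\operatorname{ord}\Delta$. We rescale the coordinates so that one monomial dominates the lowest homogeneous part of $\Delta$. This part then has no zeros on the cone
$$\mathcal C=\{tv\mid t\in\mathbb C^*,\ \tfrac14\le|v_h|\le2\text{ for all }h\}.$$
We extend each $\eta\in W^*$ by zero on the orthogonal complement of $W$.

**Definition 5.2.** Fix $q\ge1$. A tuple $P=(P_j)$ of vector fields of weight zero is *$\rho$-admissible* if $P-Y^{[q]}=\sum_{|Q|>q}p_Qz^Q$ with
$$\sum|p_Q|\,|Q|^q\rho^{|Q|-q}\le1.\tag{5}$$

**Proposition 5.3.** *Assume* (A). *There are $q$, $\kappa$ and $\rho_*>0$ such that, for all $\rho\le\rho_*$, all $\rho$-admissible $P$, all $\eta\in\Sigma$ and all $N\ge2$, the map $F$ with components*
$$F_l=\langle\eta,\pi K_l(P)\rangle$$
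*is $(N,N^{-\kappa},\kappa)$-regular on $\mathbb D_\rho$.*

*Proof.* Since $\Sigma$ is compact, it suffices to find, for each $\eta_0\in\Sigma$, a neighbourhood on which the statement holds for every large $q$, with $\rho_*$ depending on $q$.

*Step 1: comparison with a polynomial map.* By (A) and prime avoidance, there are $b_1,b_2\in\mathcal M$ such that $\langle\eta_0,b_1\rangle$ and $\langle\eta_0,b_2\rangle$ are coprime. Write $\Delta b_k=\sum_lu_{kl}\,\pi K_l(Y)$. For small $\rho$ define $g=(g_1,g_2)$ on $\mathcal C\cap\mathbb D_\rho$ by
$$g_k=\frac1{\Delta^{[q]}}\sum_lu_{kl}^{[q]}F_l .$$
Then
$$|F(z)|\ge c\,|z|^{\kappa_0}|g(z)|.\tag{6}$$
By (5) we have $|\partial^\alpha(P-Y^{[q]})(z)|\le|z|^{q-|\alpha|}$ for $|\alpha|\le q$. Leibniz's rule therefore gives, on $\mathcal C\cap\mathbb D_\rho$,
$$\bigl|\partial^\alpha\bigl(g_k-\langle\eta,b_k^{[q]}\rangle\bigr)(z)\bigr|\le C|z|^{q-\kappa_0-|\alpha|}\qquad(|\alpha|\le q).\tag{7}$$
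The constants do not depend on $P$, $\eta$, $\rho$.

If one of the $\langle\eta_0,b_k\rangle$ is a unit, then $|g|$ is bounded below for $\eta$ near $\eta_0$ and $\rho$ small, and we can take $w=0$.

Otherwise the two series generate an ideal of height two. Together with $n-2$ generic linear forms they generate an ideal of finite colength $\mu$. Let $T_0$ be the Taylor polynomial of degree $4n\mu$ of the pair. By Nakayama's lemma it satisfies the hypothesis of Lemma 5.2.

Take $q\ge\kappa_0+4n\mu+2$. By (7), the derivatives of $g$ of order $4n\mu+1$ are bounded. Also, if $\eta$ is near $\eta_0$ and $\rho$ is small, the Taylor polynomial of degree $4n\mu$ of $g$ at any point of $\mathcal C\cap\mathbb D_\rho$ is close enough to $T_0$ for Lemma 5.2 to apply. The required neighbourhood of $\eta_0$ does not depend on $q$.

*Step 2: covering the set where $g$ is small.* We use local Taylor approximation, as in [Y]. Fix $v$. For $\varrho=2^{-k}\rho e^{-1/N}$, $k\ge0$, put
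$$\mathcal S_\varrho=\{t(v+w)\mid\varrho/2\le|t|<\varrho,\ |w|\le1/N\},\qquad\varepsilon=(\varrho/N)^{8n}.$$
Cover $\mathcal S_\varrho$ by $C\varepsilon^{-1/2}$ balls of radius $\varepsilon^{1/(4n)}=(\varrho/N)^2$ centred in $\mathcal S_\varrho$. The segment from the centre of such a ball to a point of $\mathcal S_\varrho$ in the ball lies in $\mathcal C\cap\mathbb D_\rho$. So at that point $g$ differs from its Taylor polynomial at the centre by at most $C\varepsilon^\mu(\varrho/N)^2\le\varepsilon^\mu/2$.

By Lemma 5.2, the set
$$\mathcal B_\varrho=\{z\in\mathcal S_\varrho\mid|g(z)|\le\varepsilon^\mu/2\}$$
is covered by $C\varepsilon^{-1/2}\varepsilon^{4-2n}$ balls of radius $\varepsilon$.

*Step 3: the choice of $w$.* Suppose that $t(v+\zeta w)$ lies in one of these balls, with centre $z_0$, for some $|\zeta|=1$ and $\varrho/2\le|t|<\varrho$. Then $w$ is within $2\varepsilon/\varrho$ of $\zeta^{-1}(z_0/t-v)$. This point depends in a uniformly Lipschitz way on $(\zeta,t/\varrho)$, which ranges over a bounded set of real dimension three. Hence these $w$ form a set of volume at most $C(\varepsilon/\varrho)^{2n-3}$.

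Summing over the balls, the volume of the set of $w$ for which some $t(v+\zeta w)$ of this kind lies in $\mathcal B_\varrho$ is at most
$$C\varepsilon^{1/2}\varrho^{3-2n}=C\varrho^{2n+3}N^{-4n}.$$
If $\rho_*$ is small, the sum over all $\varrho$ is less than the volume of $\{|w|\le1/N\}$. So there is $w$ with $|g(t(v+\zeta w))|\ge\frac12(|t|/N)^{8n\mu}$ for all $\zeta$ and all $0<|t|<\rho e^{-1/N}$. By (6) we can take $\kappa=\kappa_0+8n\mu+1$. $\square$

In the algebraic case only integer weights have to be considered.

**Proposition 5.4.** *Let $\mathcal N$ be an algebraic toric family satisfying condition* (i) *of Theorem 1.6. There are $C$ and $\rho_*>0$ such that, for all $\gamma\in\Gamma$, $N\ge2$ and $\rho\le\rho_*$, the map $F_\gamma=(m_j+\langle\xi,a_j\rangle)_j$ is $(N,(N|\gamma|)^{-C},0)$-regular on $\mathbb D_\rho$.*

*Proof.* Take $\rho_*$ rational and so small that (i) holds on $\mathbb D_{3\rho_*}$ and the graphs of the $a_j$ over this polydisc are semialgebraic over $\mathbb Q$. By the Tarski-Seidenberg theorem, the function
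$$\delta(\gamma,N)=\min_v\ \max_{|w|\le1/N}\ \min_{|t|\le\rho_*,\,|\zeta|=1}|F_\gamma(t(v+\zeta w))|$$
of the real variables $\gamma$ and $N\ge2$ is semialgebraic over $\mathbb Q$. Here $v$ ranges over the unit torus.

Let $\gamma\in\Gamma$. By Lemma 2.2, $O\notin\mathcal R_\gamma$. For fixed $v$, the points $\zeta^{-1}(z/t-v)$ with $z\in\mathcal R_\gamma$, $t\ne0$ and $|\zeta|=1$ form a set of real dimension at most $(2n-4)+3<2n$. So the inner minimum is positive for almost every $w$. By continuity in $v$ we get $\delta(\gamma,N)>0$.

The graph of $\delta$ is described by the signs of finitely many polynomials with integer coefficients. At given $(\gamma,N)$, one of them must vanish at $\delta(\gamma,N)$ without vanishing identically in the last variable; otherwise the graph would contain a vertical interval. For integer $(\gamma,N)$, the number $\delta(\gamma,N)$ is thus a non-zero root of a non-zero polynomial whose coefficients are integers of size at most $(N|\gamma|)^{C}$. Cauchy's bound for roots gives the assertion. $\square$

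## 6. Convergence of the normalization

We treat two cases together.

(I) The family satisfies $(\omega)$ and (A). We use the coordinates and the integer $q$ of Proposition 5.3. For a periodic vector field $R$ we put $R^*=R^0$.

(II) The family has as a formal normal form an algebraic toric family satisfying (i) of Theorem 1.6. We use the coordinates given by Theorem 2.4 for the map $\mathcal L$ of section 4. In this case "$\rho$-admissible" means $P=Y$, and we put $R^*=0$ and $\omega_N=1$.

In both cases a $\rho$-admissible tuple is admissible for all smaller radii. When $\rho$ is small it satisfies $\|P\|_\rho\le1/8$.

**Proposition 6.1.** *There is $C$ with the following property. Let $N\ge C$, $\rho\le1/C$ and $\sigma>1/N$. Suppose that the fields $V_j=P_j+R_j$ satisfy* (1) *for some formal $\Psi$, that $P$ is $\rho$-admissible, and that $\operatorname{ord}R>N$ and $\|R\|_{\sigma,\rho}<\infty$. Then there is a periodic vector field $\psi$ of order greater than $N-C$ such that*
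$$[D_j+P_j,\psi]\equiv_{3N/2}R_j-R_j^*,\qquad\|\psi\|_{\sigma-1/N,\,\rho e^{-2/N}}\le\Bigl(\frac N{\rho\,\omega_{2N}}\Bigr)^C\|R\|_{\sigma,\rho}.$$

*Proof.* For $\gamma\ne0$ we take the components $\psi^\gamma$ of Lemma 4.1, truncated at degree $3N/2$. By (2) they solve the equation in non-zero weights. Only weights in $\Gamma_{2N}$ occur. Since the norms are additive over weights, we can estimate each $\psi^\gamma$ separately, after removing the factor $e^{2\pi i\langle m,x\rangle}$.

In case (I), let $\eta=\gamma|_W/\omega(\gamma)$, and let $F$ be as in Proposition 5.3. Apply Lemma 4.2 to $Y'$ and to the relation $K_l(Y')$. Since $\pi K_l(Y')$ has coefficients in $W$ and $Y'\equiv_NP$, we have $\phi\equiv_N2\pi i\,\omega(\gamma)F_l$. The fields $\psi^\gamma$ and $R^\gamma$ have order greater than $N$. So, up to degree $2N$, we may replace $Y'$ by $P$ in the coefficients $c_j$ and $B$ of (4). Using (2) we obtain
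$$F_l^2\psi^\gamma\equiv_{2N}E_l:=\frac{2\pi i\,\omega(\gamma)F_l-B(P)}{(2\pi i\,\omega(\gamma))^2}\sum_jc_j(P)R_j^\gamma .$$
By admissibility, $P$ and $\mathrm dP$ are uniformly bounded on $\mathbb D_\rho$. So $F$ is uniformly bounded, and $|E_l|\le C\omega_{2N}^{-2}\|R^\gamma\|_\rho$. Proposition 5.3 and Lemma 5.1 give the estimate.

In case (II) we argue in the same way with the relations $Y_j=a_j\cdot Z$, the map $F_\gamma$ and Proposition 5.4. This costs an additional power of $|\gamma|$. Since $|\xi|\le CN$, the quantity $|\gamma|^Ce^{-|m|/N}$ is bounded by a power of $N$. So the additional factor is absorbed by the loss $1/N$ in $\sigma$.

It remains to treat the weight zero in case (II). By Lemma 4.3 and Theorem 2.4, there is $\tilde\psi$ of order greater than $N-C$ with $\mathcal L\tilde\psi\equiv_{3N/2}R^0$ and $\|\tilde\psi\|_\rho\le\rho^{-C}\|R^0\|_\rho$. We take $\psi^0=-\tilde\psi^0$. $\square$

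**Theorem 6.2.** *In both cases there is a formal transformation $\chi$ of weight zero such that $\Psi\circ\chi$ converges, where $\Psi$ is given by Proposition 3.1. In case* (II) *we also have $\chi^*Y_j=Y_j$.*

*Proof.* Let $C$ be the constant of Proposition 6.1. We choose a large constant $c$, and then an integer $N_0$ large compared with $c$ and $C$. Put $N_{\nu+1}=\lfloor3N_\nu/2\rfloor$. We construct successive holomorphic changes of coordinates such that, at step $\nu$,
$$V=P+R,\qquad P\text{ is }\rho_\nu\text{-admissible},\qquad\operatorname{ord}R>N_\nu,\qquad\|R\|_{\sigma_\nu,\rho_\nu}\le1.\tag{8}$$

To start, pull back by $\Psi^{[N_0]}$. Take $P=Y^{[N_0]}$ in case (I) and $P=Y$ in case (II). The width $\sigma_0>0$ can be fixed independently of $N_0$. If $\rho_0$ is small, then (8) holds, and in case (I) the sum in (5) is at most $1/2$.

Assume (8), and drop the index $\nu$. Put
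$$\Omega=\frac N{\rho\,\omega_{2N}},\qquad\bar\rho=\rho\,\Omega^{-c/N},\qquad\rho'=\bar\rho e^{-3/N},\qquad\sigma'=\sigma-\frac2N .$$
Since $\operatorname{ord}R>N$, we have $\|R\|_{\sigma,\bar\rho}\le\Omega^{-c}$. Since $N\ge c$, we have $N/(\bar\rho\,\omega_{2N})\le\Omega^2$. Proposition 6.1, applied with radius $\bar\rho$, gives $\psi$ of norm at most $\Omega^{2C-c}$.

If $c$ is large, Cauchy's estimates show that $\psi$ and its first derivatives in $x$ and $z$ have $(\sigma',\rho')$-norm at most $\Omega^{-3}\le\bar\rho/N$. In particular, each component of $\mathrm{Id}+\psi$ has norm at most $\bar\rho$. The pull-back of $D_j+V_j$ by $\mathrm{Id}+\psi$ is $D_j+V_j'$, where
$$V_j'=(I+\mathrm d\psi)^{-1}\bigl(V_j\circ(\mathrm{Id}+\psi)-D_j\psi\bigr).$$
Hence $\|V'\|_{\sigma',\rho'}\le1/2$.

Put $P'=P+R^*$ and $R'=V'-P'$, so that $\|R'\|_{\sigma',\rho'}\le1$. Moreover
$$V_j'\equiv_{2N-2C}P_j+R_j-[D_j+P_j,\psi]\equiv_{3N/2}P_j',$$
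so $\operatorname{ord}R'>N_{\nu+1}$. In case (I), the sum in (5) at radius $\rho'$ increases by at most $(qN/\rho')^q\Omega^{-c}$, which is at most $1/N$ if $c$ is large. For large $N_0$ we have $\sum1/N_\nu<\min(1/2,\sigma_0/4)$. So admissibility is preserved and $\sigma_\nu\ge\sigma_0/2$. This completes the induction.

The radii satisfy
$$\log\frac1{\rho_{\nu+1}}=\Bigl(1+\frac c{N_\nu}\Bigr)\log\frac1{\rho_\nu}+\frac c{N_\nu}\log\frac{N_\nu}{\omega_{2N_\nu}}+\frac3{N_\nu}.$$
The $N_\nu$ grow geometrically and $\omega_N$ is non-increasing. By $(\omega)$ the last two terms are summable, so $\rho_\nu$ decreases to a positive limit $\rho_\infty$.

The components of $(\mathrm{Id}+\psi_0)\circ\dots\circ(\mathrm{Id}+\psi_\nu)$ have $(\sigma_0/2,\rho_\infty)$-norm at most $\rho_0$, and each of their jets is eventually constant. Their limit, composed with $\Psi^{[N_0]}$, is therefore a convergent periodic transformation $\Psi'$. It pulls the original fields back to $D_j+P_j^\infty$, where $P^\infty$ has weight zero, and $P^\infty=Y$ in case (II). By the last assertion of Lemma 4.1, $\chi=\Psi^{-1}\circ\Psi'$ has weight zero. $\square$

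*Proof of Theorem 1.3.* Combine Theorem 6.2 in case (I) with Proposition 3.1. In the holomorphic coordinates given by $\hat\Phi\circ\chi$ we have $f_j^\tau=\exp(\chi^*Y_j)$. $\square$

**Remark 6.3.** For a fixed $\xi$, only finitely many of the sets $\mathcal R_{(m,\xi)}$ meet a given small compact neighbourhood of $O$, and by Lemma 2.2 none of them contains $O$. So condition (i) of Theorem 1.6 is not affected by finitely many values of $\xi$.

*Proof of* (i)$\Rightarrow$(ii)$\Rightarrow$(iii) *in Theorem 1.6.* Passing from $\mathcal N$ to $\mathcal N_k$ creates only finitely many new values of $\xi$. So $\mathcal N_k$ also satisfies (i). After a linear change of coordinates, a family formally conjugated to $\mathcal N_k$ is in case (II). By Theorem 6.2 and Proposition 3.1, $\hat\Phi\circ\chi$ converges. Since $\tau=1$ and $\chi^*Y_j=Y_j$, it conjugates the family to $\mathcal N_k$. The second implication is clear. $\square$

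## 7. Divergence along resonant hypersurfaces

The next result completes the proof of Theorem 1.6. Its proof does not use algebraicity.

**Proposition 7.1.** *If condition* (i) *of Theorem 1.6 fails, then there is a commuting family formally conjugated to $\mathcal N_1$ that admits no holomorphic normalization.*

*Proof.* Let $U$ be a polydisc on which the $a_j$ are holomorphic. There are weights $\gamma_k=(m^{(k)},\xi_k)\in\Gamma$ and hypersurfaces $H_k\subset\mathcal R_{\gamma_k}$ of $U$ whose distance from $O$ tends to zero. We take $H_k$ to be the union of all components of codimension one, so that it is invariant under $\mathbb T^r$. By Remark 6.3, $O\notin H_k$, and we may assume that the $\xi_k$ are distinct and non-zero.

Let $q_k$ be a reduced equation of $H_k$ on $U$. For $\theta\in\mathbb T^r$ we have $q_k\circ\theta=q_ke^{c_\theta}$ with $c_\theta$ holomorphic and $c_\theta(O)=0$. Replacing $q_k$ by $q_k\exp\int c_\theta\,\mathrm d\theta$, we may assume that $q_k$ is invariant.

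Next we choose a coordinate $y$, passing to a subsequence.

- If infinitely many $\xi_k$ have the form $\Theta^TQ_k$ with $Q_k\in\mathbb N^n$, let $y$ be the additional coordinate.
- Otherwise we may assume that none has this form, and that $\xi_k=\Theta^T(Q_k-e_h)$ with $h$ fixed. Then $z_h$ divides neither $z^{Q_k}$ nor any invariant monomial, and we let $y=z_h$.

In both cases $a_j$, $q_k$ and $z^{Q_k}$ are independent of $y$, the field $z^{Q_k}\partial_y$ has weight $(0,\xi_k)$, and $|Q_k|\to\infty$. We may assume that $|Q_k|\ge2$. Let $\Phi$ be the formal map that fixes the other coordinates and sends $y$ to
$$y+\sum_kc_k\frac{z^{Q_k}}{q_k},\qquad c_k\ne0 .$$

A map of $\mathcal N_1$ multiplies $y$ by a unit $\ell_j$. Pulling back by $\Phi$ changes only the $y$-components of the maps and vector fields of $\mathcal N_1$. It adds to them, respectively,
$$\ell_j\sum_kc_kz^{Q_k}\frac{1-e^{2\pi i\langle\xi_k,a_j\rangle}}{q_k}\qquad\text{and}\qquad-2\pi i\sum_kc_kz^{Q_k}\frac{\langle\xi_k,a_j\rangle}{q_k}.$$
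The numerators vanish on $H_k$, so every term is holomorphic on $U$. If the $c_k$ decrease fast enough, $\Phi^*\mathcal N_1$ is a holomorphic commuting family.

Suppose that it has a holomorphic normalization. By Remark 2.1 this has the form $\Phi^{-1}\circ\chi$ with $\chi$ of weight zero. Its part of weight zero is $\chi$. So $\chi$ converges, and hence so does $\Phi$. But then all the weight components $c_kz^{Q_k}/q_k$ of $\Phi$ are holomorphic on a common polydisc. This is impossible, because $H_k$ meets that polydisc for large $k$, and no component of $H_k$ is a coordinate hyperplane. $\square$

## 8. Construction of torus actions

We first explain how Theorem 1.3 contains the earlier results.

**Remark 8.1.** If $\mathcal M$ is generated by constant vectors, then every $J(\eta)$ with $\eta\neq0$ is the unit ideal, and (A) holds. This happens in each part of Theorem 1.2.

In part (i) we have $W=\mathbb C\varphi_1$, and $(\omega)$ is the Brjuno condition.

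In part (ii) we replace $G$ by the Zariski closure of $\exp\mathfrak s$. The proof is unchanged, because this torus commutes with the normal form and Lemma 2.2 still holds. Then $W$ is identified with $\mathfrak s$, and $(\omega)$ is Stolovitch's condition.

In part (iii) the first integrals are annihilated by the semisimple parts of the $Y_j$, and hence by the $Z_k$. So the $Z_k$ lie in the $\mathcal K$-span of the $Y_j$. Thus $\mathcal M=\hat{\mathcal O}^r$, and the $\omega_N$ are bounded below.

*Proof of Corollary 1.4.* Let $b_j\in\mathcal M$ come from the relation $Y_j=a_j\cdot Z$. For a non-zero *real* vector $\gamma=(m,\xi)$ we have $\langle\gamma,b_j\rangle=m_j+\langle\xi,a_j\rangle$. Either one of these series is a unit, or $\xi\ne0$ and they are the series $\langle\xi,a_j-a_j(O)\rangle$. In both cases they have no common non-invertible factor.

In particular, restriction to $W$ is injective on $\mathbb R^{s+r}$. So $\omega(\gamma)\ge c|\gamma|$, which gives $(\omega)$. Every element of $\Sigma$ is the restriction of a non-zero real vector, which gives (A). $\square$

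*Proof of Corollary 1.5.* The resonant monomials in the $h$-th coordinate are the $z_hu^K$ with $K\in\mathbb N^d$. Hence
$$Y_j=\sum_hv_{j,h}(u)z_h\partial_h,\qquad v_j=v_j(0)+\tau A_ju+O(u^2).$$
The equation $[Y_1,Y_2]=0$ reads
$$\frac{\partial v_2}{\partial u}\,Y_1(u)=\frac{\partial v_1}{\partial u}\,Y_2(u).$$
Since $(A_1\ A_2)$ has rank $2d$, it forces $Y_1(u)=Y_2(u)=0$. So $v_j=2\pi i\,\Theta a_j$ for some $a_j$, and the normal form is toric.

Write a non-zero real $\xi$ as $\Theta^TQ$, with $Q$ outside the span of the $P_l$. As series in $u$, the $\langle\xi,a_j-a_j(O)\rangle$ have linear parts $\frac{\tau}{2\pi i}Q^TA_ju$, which are independent. So they are part of a system of $d$ generators of the ideal $(u_1,\dots,u_d)$ of $\hat{\mathcal O}$. This ideal has height $d$ because the supports of the $P_l$ are disjoint. The two series are therefore coprime, and Corollary 1.4 applies. In holomorphic normalizing coordinates the $u_l$ are first integrals. $\square$

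**Example 8.2.** Let $n=6$, $u_1=z_1z_2z_3$ and $u_2=z_4z_5z_6$. For $Q\in\mathbb R^6$ put
$$\xi=(Q_1-Q_3,\ Q_2-Q_3,\ Q_4-Q_6,\ Q_5-Q_6),$$
and define $A_1$, $A_2$ by
$$Q^TA_1=(\xi_1+i\xi_2,\ \xi_3+i\xi_4),\qquad Q^TA_2=(-\xi_3+i\xi_4,\ \xi_1-i\xi_2).$$
The four entries are independent linear forms, and the determinant of the two rows is $\xi_1^2+\dots+\xi_4^2$.

So every commuting pair with this group $G$, and with matrices close to $A_1$ and $A_2$, commutes with a holomorphic action of $\mathbb T^4$ and has two holomorphic first integrals. The eigenvalues may lie on the unit circle and be arbitrarily Liouville, and nothing is assumed about the higher order terms.

**Example 8.3.** Let $E\subset\mathbb C^2$ be an irreducible algebraic curve defined over $\mathbb Q$. Let $\alpha^0\notin\mathbb Q^2$ be a smooth real point of $E$ with algebraic coordinates. Parametrize $E$ near $\alpha^0$ by $u\mapsto\alpha(u)$, where $u$ is one of the coordinates of $\alpha-\alpha^0$. Consider the commuting germs
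$$f_j(u,z,y)=\bigl(u,\ e^{2\pi i\alpha_j(u)}z,\ y\bigr),\qquad j=1,2,$$
of $\mathbb C^3$. The resonant hypersurfaces are the planes $\{u=u_0\}$ with $\alpha(u_0)\in\mathbb Q^2$.

By Theorem 1.6, *every pair formally conjugated to $(f_1,f_2)$ is holomorphically conjugated to it if and only if the rational points of $E$ do not accumulate at $\alpha^0$.* This always holds when $E$ has geometric genus at least two, by Faltings' theorem [F]. It always fails for the parabola $\alpha_2=\alpha_1^2$.

For all these curves $W=\mathbb C^3$, so $(\omega)$ holds. Condition (A) fails, because the resonance ideal in the direction $(-\alpha^0,1)$ is contained in $(u)$. Thus, once (A) fails, convergence can depend on the arithmetic of the whole normal form, and not only on that of its eigenvalues.
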